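\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}
\newenvironment{proof}{\par\noindent{\bf Proof:}}{\hfill$\Box$\par\medskip}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title{Resolution Refutations of Dense Random Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A resolution refutation is a certificate that a CNF formula is unsatisfiable. Random $k$-CNF formulas with $n$ variables and $m$ clauses have refutations of polynomial size once $m$ is about $n^{k-1}$, whereas superpolynomial lower bounds were known only for $m$ below $n^{k/2}$.

We prove that $k-1$ is the correct exponent. For fixed $k\ge3$ and $\epsilon>0$, if $m\le n^{k-1-\epsilon}$ then with high probability every resolution refutation has size
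$$n^{\Omega(\log n/\log\log n)},$$
and every regular refutation has size $\exp(n^{\Omega(1)})$. We also determine the size of the smallest tree-like refutation, up to a constant factor in the exponent and a polynomial factor. It becomes polynomial at $m=\Theta(n^{k-1}/\log^{2k-4}n)$, which improves the bound $n^{k-1}/\log^{k-2}n$ of Beame, Karp, Pitassi and Saks.
\end{abstract}
\newpage

\section{Introduction}

In \emph{resolution} we are given a CNF formula $F$, viewed as a set of clauses, and we derive new clauses by the rule
$$\frac{C\vee x\qquad C'\vee\neg x}{C\vee C'}\,.$$
A \emph{refutation} is a derivation of the empty clause. We regard it as a directed acyclic graph in which every derived clause points to its two premises.

\begin{definition}
The \emph{size} of a refutation is its number of clauses, its \emph{depth} is the length of its longest directed path, and its \emph{width} is the largest number of literals in one of its clauses. A refutation is \emph{regular} if no variable is resolved twice along a path, and \emph{tree-like} if its graph is a tree. We write $S_T(F)$ for the smallest size of a tree-like refutation of $F$, with $S_T(F)=\infty$ if $F$ is satisfiable.
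\end{definition}

Backtracking (DPLL) algorithms produce tree-like refutations, and clause learning algorithms produce general ones. Lower bounds on size are therefore lower bounds on their running times.

Random formulas are a standard test case. Fix $k\ge3$. In the random formula $F_k(n,m)$, each of the $2^k\binom nk$ clauses on $k$ distinct variables appears independently with probability $p=m/(2^k\binom nk)$. Adding clauses can only make a formula easier to refute, and the basic question is how large $m$ must be before refutations of polynomial size exist. For $k=3$ the answer was known to lie between $n^{3/2-\epsilon}$ and $n^2/\log n$.

We approach this question through unit propagation, which is a contagious process: a variable receives a value once it lies in a clause whose other literals are all false. The decisions of a backtracking algorithm are the seeds of this process. This allows us to use the ideas with which Feige, Krivelevich and Reichman \cite{FKR} found the size of the smallest contagious set in a random graph.

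\subsection{Our results}

Throughout the paper we set
$$d:=\left(\frac mn\right)^{1/(k-2)},\qquad t:=\frac nd,\qquad\mbox{so that}\qquad m=\frac{n^{k-1}}{t^{k-2}}\,.$$
For $k=3$, $d$ is the clause density. An event holds with high probability (w.h.p.) if its probability tends to $1$ as $n\to\infty$. All constants may depend on $k$.

\begin{theorem}\label{thm:general}
There is $c>0$ with the following property. Let $F\sim F_k(n,m)$ with $d\ge4$ and $t\ge(\log n)^{200}$. Then w.h.p.\ the size $S$ and the depth $\tau$ of every resolution refutation of $F$ satisfy
$$\log\tau\cdot\log\log S\ \ge\ c\log^2t .$$
\end{theorem}

Every refutation has $\tau\le S$, and a regular one has $\tau\le n$. Taking $t=n^{\epsilon/(k-2)}$ and using monotonicity in $m$, we obtain the following.

\begin{corollary}\label{cor:general}
Fix $\epsilon>0$ and let $m\le n^{k-1-\epsilon}$. Then w.h.p.\ every resolution refutation of $F_k(n,m)$ has size $n^{\Omega(\log n/\log\log n)}$, and every regular refutation has size $\exp(n^{\Omega(1)})$. The implied constants depend on $\epsilon$.
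\end{corollary}

More generally, Theorem~\ref{thm:general} excludes refutations of polynomial size whenever $\log t/\sqrt{\log n\log\log n}\to\infty$. The threshold for their existence is thus $m=n^{k-1-o(1)}$. For tree-like refutations we can be more precise.

\begin{theorem}\label{thm:tree}
There are $d_0,c,C>0$ such that if $F\sim F_k(n,m)$ and $d_0\le d\le n$, then w.h.p.
$$2^{ct/\log d-k}\ \le\ S_T(F)\ \le\ n^{C}\,2^{Ct/\log d}.$$
Moreover, a DPLL algorithm with a polynomial time splitting rule w.h.p.\ refutes $F$ in time $n^{C}2^{Ct/\log d}$.
\end{theorem}

\begin{corollary}\label{cor:tree}
If $m=\Omega(n^{k-1}/\log^{2k-4}n)$ then w.h.p.\ $F_k(n,m)$ has a tree-like refutation of polynomial size. If $m=o(n^{k-1}/\log^{2k-4}n)$ then w.h.p.\ it has none.
\end{corollary}

\subsection{Related work}

Chv\'atal and Szemer\'edi \cite{CS} proved that random formulas of constant density require exponential size. The range of $m$ was extended by Beame and Pitassi \cite{BP}, by Beame, Karp, Pitassi and Saks \cite{BKPS}, and by Ben-Sasson and Wigderson \cite{BW}. It was brought to $m\le n^{k/2-\epsilon}$ by Ben-Sasson \cite{Ben}. That bound combines a lower bound $w$ on the width with the inequality $S\ge\exp(\Omega((w-k)^2/n))$ of \cite{BW}. The width is roughly $t$, so the inequality says nothing when $t\le\sqrt n$, that is, when $m\ge n^{k/2}$. In general the inequality is essentially tight \cite{BoG}. To the best of our knowledge, no superpolynomial lower bound was known for $m\ge n^{k/2}$, even for regular refutations. A similar obstacle was overcome for the weak pigeonhole principle by Raz \cite{Raz} and Razborov \cite{Razborov}, by different methods from ours.

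The exponent $k/2$ is also the point at which spectral algorithms start to refute random formulas in polynomial time \cite{FGK,FO,AOW}. Corollary~\ref{cor:general} shows that for $n^{k/2+\epsilon}\le m\le n^{k-1-\epsilon}$ no polynomial time algorithm based on resolution can do the same. Short refutations of random 3-CNF formulas in stronger proof systems are studied in \cite{FKO,MT}.

As for upper bounds, it is shown in \cite{BKPS} that DPLL with a fixed order of the variables takes time $2^{\Theta(t)}$, up to polynomial factors. This is polynomial when $m=\Omega(n^{k-1}/\log^{k-2}n)$, and we know of no better earlier bound, even for general resolution. Ben-Sasson and Galesi \cite{BG} proved that $S_T(F)\ge\exp(\Omega(n/d^{1+\epsilon}))$ for $k=3$. The lower bound in Theorem~\ref{thm:tree} is a sharpening of theirs, and the upper bound shows that a good splitting rule saves a factor of $\log d$ in the exponent. The rule we analyze is a form of the lookahead rules used in practice \cite{LA}.

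Feige, Krivelevich and Reichman \cite{FKR} discovered the same logarithmic saving in bootstrap percolation. They observed that the vertices which lack only one active neighbor span a subcritical random graph, and that one seed placed in an unusually large component activates that whole component. As the active set doubles, the available components grow and seeds become more productive. Their matching lower bound counts subgraphs of an intermediate size whose density is within $1/\log d$ of the critical value. We use both halves of this argument.

\subsection{Overview of proof techniques}

We take $k=3$ in this overview. Suppose that $s<t$ variables have been assigned. The clauses with one false literal then form a random 2-CNF formula of density about $s/t$. As in \cite{FKR}, we look for unusually large components. Some variable starts a chain of about $\log d/\log(t/s)$ implications from each of its two values, so a split on it assigns that many variables in both branches. Summing over the doublings of $s$, we find that $O(t/\log d+\log t)$ splits bring $s$ to a large multiple of $t$. At that point the 2-CNF formula is unsatisfiable.

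Both lower bounds start from a count like that of \cite{FKR}: every set of $a\le c_0t$ clauses contains at least $(1+1/\log d)a$ variables. This quickly gives the width bound behind Theorem~\ref{thm:tree}. It also gives a converse to the seeding argument, namely that a decision never has to commit more than one small component. An adversary can assign variables in \emph{blocks} of size $O(\log d)$, choosing the value of any one variable in each new block, and can discard blocks at will. It never falsifies a clause as long as it keeps at most $M=\Theta(t/\log^2d)$ blocks. Structures of this kind come from work on proof space \cite{BG,BBG}.

The main new step turns this into a bound on size. The adversary walks from the empty clause towards the clauses of $F$ along falsified clauses, as in \cite{Pudlak}. It must avoid the clauses of a certain width $W$, which we call targets. The usual method satisfies all targets by one random restriction. That takes about $(n/W)\log S$ variables, far more than the adversary can keep. Our adversary instead predicts which targets are being approached, by a potential in the style of Erd\H{o}s and Selfridge \cite{ES}, and assigns a sparse random sample of their variables in advance.

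The difficulty is to decide when these assignments may be discarded. We divide time into nested windows, each consisting of about $\sqrt M$ windows of the level below. Every window makes its own predictions, and its assignments are kept for as long as the current clause depends on many blocks assigned within that window. If a target were reached, then in every window almost all of its blocks would come from $O(\log S)$ subwindows. With $J$ levels this leaves room for too few blocks, unless $(\log S)^J$ is at least a fixed power of $M$. Since $J$ is about $\log\tau/\log M$, Theorem~\ref{thm:general} follows.

\subsection{Preliminaries and notation}

We write $V(A)$ for the set of variables occurring in a clause or a set of clauses $A$. The size of a partial assignment is the number of variables it assigns. Logarithms are to base $2$, except for $\ln$, and $n$ is always assumed to be large. Since our bounds are monotone in the formula, they also hold for formulas with exactly $m$ random clauses.

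We use Chernoff's bound in the form $\Pr[X>2\mu]\le e^{-\mu/3}$, where $X$ is binomial with mean $\mu$. We also use two known results.

\begin{lemma}[\cite{BW}]\label{lem:BW}
A $k$-CNF formula with a tree-like refutation of size $S$ has a refutation of width at most $k+\log S$.
\end{lemma}

\begin{lemma}[\cite{APT}]\label{lem:APT}
An unsatisfiable set of binary clauses has a variable such that, for each of its two values, unit propagation falsifies a clause.
\end{lemma}

\subsection{Organization}

Section~\ref{sec:tree} proves Theorem~\ref{thm:tree}, starting with the upper bound. Section~\ref{sec:general} proves Theorem~\ref{thm:general}, and relies on Section~\ref{sec:tree} only through Lemmas~\ref{lem:expand} and~\ref{lem:width}. Section~\ref{sec:concl} discusses what remains open.

\section{Tree-like refutations}\label{sec:tree}

\subsection{Upper bound}

Let $\rho$ be a partial assignment of size $s\ge k-2$. A binary clause on unassigned variables is \emph{present} for $\rho$ if adding to it some $k-2$ literals that are false under $\rho$ gives a clause of $F$. For fixed $\rho$ these events are independent. Since $p\ge m/(2n)^k$ and $\binom s{k-2}\ge(s/k)^{k-2}$, each has probability
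\begin{equation}\label{eq:q}
q_s=1-(1-p)^{\binom s{k-2}}\ \ge\ \min\left\{\frac12,\ \frac{\kappa}{n}\left(\frac st\right)^{k-2}\right\},\qquad \kappa:=2^{-k-1}k^{2-k}.
\end{equation}
Put $K=100/\kappa$, and take $d_0\ge4K$, so that $Kt\le n/4$.

\begin{lemma}\label{lem:finish}
W.h.p., for every partial assignment of size $\lceil Kt\rceil$ the set of present clauses is unsatisfiable.
\end{lemma}
\begin{proof}
By (\ref{eq:q}), each binary clause is present with probability at least $100/n$. An assignment of the remaining variables falsifies at least $n^2/9$ binary clauses. There are at most $3^n$ partial assignments and $2^n$ ways to complete each, so the failure probability is at most $6^ne^{-100n/9}=o(1)$.
\end{proof}

For $k-2\le s<Kt$ define
$$\pi_s=\frac\kappa8\left(\frac s{Kt}\right)^{k-2},\qquad j_s=\left\lfloor\frac{\log d}{8\log(1/\pi_s)}\right\rfloor .$$
The next proof adapts the path growing argument of \cite[Lemma 2.1]{FKR}.

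\begin{lemma}\label{lem:paths}
If $d_0$ is large enough, then w.h.p.\ the following holds for every partial assignment $\rho$ whose size $s$ satisfies $k-2\le s<Kt$. There is an unassigned variable $x$ such that each of the literals $x$ and $\neg x$ starts a chain of implications, given by present clauses, through $j_s$ further variables.
\end{lemma}
\begin{proof}
Fix $\rho$ and write $j=j_s$. We run $\lfloor n/(4\log d)\rfloor$ trials. A trial picks an unassigned variable $x$ that has not been used before, and tries to grow a chain of length $j$ from $x$ and then one from $\neg x$. To extend a chain ending in the literal $y$, it looks for an unused, unassigned variable $z$ such that $\neg y\vee z$ is present. If there is none, the trial fails. Variables placed in a chain count as used from then on.

A trial uses at most $2j+1\le\log d$ variables, so at least $n/4$ candidates for $z$ are always available. No binary clause is examined twice. By (\ref{eq:q}), each extension therefore succeeds with conditional probability at least $1-(1-q_s)^{n/4}\ge\pi_s$, and each trial with conditional probability at least $\pi_s^{2j}\ge d^{-1/4}$. All trials fail with probability at most
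$$\exp\left(-\frac n{5d^{1/4}\log d}\right).$$
The number of choices for $\rho$ is at most $(2en/(Kt))^{Kt}\le\exp(Kn\ln(2ed)/d)$. For large $d_0$ the product of these two quantities is at most $\exp(-n/(10d^{1/4}\log d))$, which is $o(1)$ since $d\le n$.
\end{proof}

\noindent{\bf The algorithm.} At each node of the search tree, run unit propagation, and backtrack if a clause is falsified. Otherwise, for every unassigned variable and each of its values, count the variables that would be assigned by setting it and propagating. A falsified clause counts as infinity. Split on a variable for which the smaller of the two counts is largest.

\begin{proposition}\label{prop:depth}
If the conclusions of Lemmas~\ref{lem:finish} and~\ref{lem:paths} hold, then the algorithm refutes $F$, and its search tree has depth at most $\log t+O(1+t/\log d)$.
\end{proposition}
\begin{proof}
Follow one branch, and let $s$ be the number of assigned variables at a node where the algorithm splits. At most $k$ splits have $s<k-2$.

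Suppose that $s\ge Kt$, and apply Lemma~\ref{lem:finish} to $\lceil Kt\rceil$ of the assigned variables. Propagation has ended without a conflict, so each of the present clauses is either satisfied or still has two unassigned variables. The latter clauses are unsatisfiable. By Lemma~\ref{lem:APT}, both children of the node are leaves.

In the remaining case $Kt/2^{i+1}\le s<Kt/2^i$ for some $0\le i\le\log(Kt)$, and then $\log(1/\pi_s)=O(i+1)$. By Lemma~\ref{lem:paths}, each child is a leaf or has at least $1+j_s=\Omega(\log d/(i+1))$ new assigned variables. The number of such splits on the branch is at most
$$\sum_{0\le i\le\log(Kt)}\left(1+O\left(\frac{(i+1)t}{2^i\log d}\right)\right)=\log t+O\left(1+\frac t{\log d}\right).$$
\end{proof}

The work at each node is polynomial. A search tree of depth $h$ gives a tree-like refutation of size $O(n2^h)$, because a propagation step is a split in which one side is a leaf. This proves the upper bounds in Theorem~\ref{thm:tree}.

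\subsection{Lower bound}

From now on we assume that $d\ge4$, and we put $\eta=1/\log d\le1/2$.

\begin{lemma}\label{lem:expand}
There is $c_0>0$ such that if $t\to\infty$, then w.h.p.\ every set $A$ of at most $c_0t$ clauses of $F$ satisfies $|V(A)|\ge(1+\eta)|A|$.
\end{lemma}
\begin{proof}
If a set of $a$ clauses violates the claim, then it lies on $v=\lfloor(1+\eta)a\rfloor$ variables. The expected number of clauses on $v$ given variables is at most $m(v/n)^k$. Using $a\le v\le2a$ and $d^\eta=2$, we bound the probability of a violation of size $a$ by
\begin{align*}
\left(\frac{en}v\right)^v\left(\frac{em}a\left(\frac vn\right)^k\right)^a
&\le\left(e^32^kd^{k-2}\left(\frac an\right)^{k-2-\eta}\right)^a\\
&=\left(e^32^{k+1}\left(\frac at\right)^{k-2-\eta}\right)^a
\le\left(e^32^{k+1}\sqrt{\frac at}\,\right)^a .
\end{align*}
For small $c_0$ this is at most $2^{-a}$, and for each fixed $a$ it tends to $0$. Hence the sum over $1\le a\le c_0t$ is $o(1)$.
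\end{proof}

The next proof uses the complexity measure of \cite{BW}, together with the usual proof of Tarsi's lemma \cite{AL}.

\begin{lemma}\label{lem:width}
If $F$ satisfies the conclusion of Lemma~\ref{lem:expand} and $c_0t\ge2$, then every refutation of $F$ has width at least $\eta c_0t/2$, and depth at least $\eta c_0t/2$.
\end{lemma}
\begin{proof}
Delete the clauses that cannot be reached from the empty clause. Let $\mu(C)$ be the smallest number of clauses of $F$ that imply $C$. By Hall's theorem, any set of at most $c_0t$ clauses can be matched to distinct variables, and so is satisfiable. Thus $\mu$ exceeds $c_0t$ at the empty clause. It is at most $1$ on $F$ and is subadditive under the resolution rule. So some clause $C$ of the refutation has $c_0t/2<\mu(C)\le c_0t$.

Let $A$ be a set of $\mu(C)$ clauses that implies $C$, and let $B\subseteq A$ maximize $|B|-|V(B)\setminus V(C)|$. By maximality and Hall's theorem, the clauses of $A\setminus B$ can be matched to distinct variables outside $V(B)\cup V(C)$. An assignment that satisfies $B$ and falsifies $C$ could be changed on these variables so as to satisfy $A$. Hence $B$ implies $C$, and so $B=A$. Comparing with the empty set gives $|V(A)\setminus V(C)|\le|A|$. Therefore $|V(C)|\ge|V(A)|-|A|\ge\eta|A|$.

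A premise has at most one more literal than its conclusion, so $C$ is at distance at least $|V(C)|$ from the empty clause.
\end{proof}

Take $c=c_0/2$. The lower bound in Theorem~\ref{thm:tree} is trivial if $ct/\log d\le k$. Otherwise $t\to\infty$, since $td=n$, and the bound follows from Lemmas~\ref{lem:BW} and~\ref{lem:width}.

\section{General refutations}\label{sec:general}

In this section we prove Theorem~\ref{thm:general}. We fix a formula $F$ that satisfies the conclusion of Lemma~\ref{lem:expand}, and set
$$b=\lfloor5\log d\rfloor,\qquad a_0=\lfloor c_0t/2\rfloor,\qquad M=\left\lfloor\frac{\eta a_0}{4b}\right\rfloor=\Theta\left(\frac t{\log^2d}\right).$$

\subsection{Blocks}

\begin{definition}
A \emph{block} is a tree on a set of at most $b$ variables, whose edges are labeled by distinct clauses of $F$ so that each label contains both endpoints of its edge. A single variable is a block. An assignment to the variables of a block is \emph{valid} if each label is satisfied by an endpoint of its edge. A \emph{packing} is a family of blocks that share no variables and no labels. It \emph{covers} the set of its labels.
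\end{definition}

Every literal on a variable of a block is true in some valid assignment. Indeed, root the tree at that variable, and satisfy each label by the endpoint farther from the root. Note also that if a packing covers $A$, then deleting edges gives a packing that covers any prescribed subset of $A$.

The following lemma is a form of the tree matching theorems of Bennett et al.\ \cite{BBG} and Roberts \cite{Roberts}. We include a short proof.

\begin{lemma}\label{lem:forest}
Let $A$ be a set of clauses of $F$ and $U$ a set of variables. If $|V(B)\cap U|\ge(1+\eta/2)|B|$ for all $B\subseteq A$, then $A$ is covered by a packing with variables in $U$.
\end{lemma}
\begin{proof}
By the max-flow min-cut theorem, we can put nonnegative weights on the incidences between $A$ and $U$ with total $1+\eta/2$ at each clause and at most $1$ at each variable. Choose weights with minimal support. The support is a forest, since weight could be shifted around any cycle. Each clause has degree at least $2$ in it.

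Regard each clause of degree $2$ as an edge between its two neighbors. This gives a forest on $U$, whose components we call parts. A part with $j$ edges has $j+1$ variables, so $(1+\eta/2)j\le j+1$ and $j\le2/\eta$.

Now contract every part in the support forest, and root each resulting tree at a part. Each clause of degree at least $3$ has at least two children. Use it to label an edge joining two of its variables that lie in different children. A part has at most one parent, so every resulting tree consists of at most two parts. It has at most $4/\eta+2\le5\log d$ variables.
\end{proof}

Call a packing $\cP$ \emph{extendable} if every set of at most $a_0$ clauses of $F$ that are not labels of $\cP$ is covered by a packing that uses no variable of $\cP$. The next lemma follows the matching games of \cite{BG,BBG}.

\begin{lemma}\label{lem:blocks}
The empty packing is extendable. If $\cP$ is extendable, then the following hold.
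\begin{enumerate}
\item Every subfamily of $\cP$ is extendable.
\item If $\cP$ has fewer than $M$ blocks and does not use the variable $x$, then a block containing $x$ can be added to $\cP$ so that it remains an extendable packing.
\item Giving valid assignments to some of the blocks of $\cP$ falsifies no clause of $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first sentence follows from Lemmas~\ref{lem:expand} and~\ref{lem:forest}. For item 1, cover the labels of deleted blocks by edges of those blocks, and cover the other clauses using the extendability of $\cP$. For item 3, a label of $\cP$ is either satisfied or has unassigned variables, and any other clause has two variables outside $\cP$.

For item 2, let $Y$ consist of $x$ and the variables of $\cP$, so that $|Y|\le Mb$. Call a clause free if it is not a label of $\cP$. Let $A^*$ be a largest set of at most $2a_0$ free clauses with
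$$|V(A^*)\setminus Y|\le(1+\eta/2)|A^*| .$$
Lemma~\ref{lem:expand} gives $|A^*|\le2|Y|/\eta\le a_0$. Let $U$ be the set of variables outside $Y\cup V(A^*)$. By the choice of $A^*$, every set $B$ of at most $a_0$ free clauses outside $A^*$ has $|V(B)\cap U|\ge(1+\eta/2)|B|$.

Cover $A^*$ by a packing $\cQ$ that avoids the variables of $\cP$ and has no isolated vertices. Its variables lie in $V(A^*)$. Add to $\cP$ the block of $\cQ$ containing $x$, or the single variable $x$ if there is no such block. Now let $A$ be a set of at most $a_0$ clauses that are not labels of the enlarged packing. We cover $A\cap A^*$ by edges of the other blocks of $\cQ$, and we cover $A\setminus A^*$ inside $U$ by Lemma~\ref{lem:forest}.
\end{proof}

\subsection{A random walk on the refutation}

Fix a refutation of size $S$ and depth $\tau$. Lemma~\ref{lem:width} gives $\tau\ge M$. Set
$$\ell=\lceil\log3S\rceil,\qquad L=\lfloor\sqrt M\rfloor,\qquad J=\left\lceil\frac{\log\tau}{\log L}\right\rceil,\qquad R=10b(2\ell)^J .$$
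Then $1\le J\le\ell$ and $R\ge20b\ell$. We shall prove the following.

\begin{theorem}\label{thm:core}
We have $R^{14}>\sqrt M$.
\end{theorem}

Suppose for a contradiction that $R^{14}\le\sqrt M$. Put
$$W=R^6,\qquad g=R^5,\qquad \xi=R^{-4}.$$
A \emph{target} is a clause of the refutation with exactly $W$ literals.

We describe a walk that starts at the empty clause and moves to a premise at each step. It stops when it reaches a target or a clause of $F$, so it makes at most $\tau$ steps. The width grows by at most one in a step, so the current clause never has more than $W$ literals.

The walk maintains an extendable packing, initially empty, in which some blocks carry valid assignments. Together these assignments falsify the current clause. Each time a block is given an assignment, we say that a new \emph{piece} is created. The piece lives, with unchanged values, until that assignment is erased. A piece is \emph{held} if it contains a variable of the current clause. At most $W$ pieces are held at any time.

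\medskip
\noindent{\bf Windows.} For $0\le i\le J$, divide $\{1,\dots,L^J\}$ into consecutive intervals of length $L^i$. These are the \emph{windows} of level $i$. A window $I$ of positive level is the union of $L$ windows $I_1,\dots,I_L$ of the level below, called its \emph{children}. By the \emph{end} of a window we mean the end of the last of its steps that the walk performs.

Every piece will have a window as its \emph{owner}. The piece \emph{belongs} to its owner and to all windows containing its owner. A window of positive level is \emph{active} from its first step until it is retired, as described below.

\medskip
\noindent{\bf Heavy variables.} Fix a window $I$ of positive level. We define by induction on $j$ which variables are \emph{heavy} for $I$ during $I_j$.

A \emph{mark} of $I$ is a triple $(x,a,c)$ with $a\le c$, such that $x$ is not heavy for $I$ during $I_a$, and $x$ lies in a piece that belongs to $I_a$ and is held at the end of $I_c$. A \emph{chain} for a target $T$ is a sequence of marks $(x_1,a_1,c_1),(x_2,a_2,c_2),\dots$ with all $x_i\in V(T)$ and with $c_i<a_{i+1}$ for all $i$. Let $\lambda_j(T)$ be the largest length of a chain for $T$ whose marks all have $c<j$. It is known before $I_j$ begins. The variable $x$ is heavy for $I$ during $I_j$ if
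$$\sum_{T:\ x\in V(T)}2^{\lambda_j(T)}\ \ge\ \theta:=\frac S{LbW},$$
where the sum is over targets. Since $\lambda_j(T)$ is nondecreasing in $j$, a heavy variable remains heavy for the rest of $I$.

\medskip
\noindent{\bf The steps.} Step $u$ of the walk has three stages. Blocks are always added by item 2 of Lemma~\ref{lem:blocks}.

\medskip
\noindent{\it Stage I (tests).} For $i=J,J-1,\dots,1$ in this order, let $I$ be the window of level $i$ containing $u$. Repeat the following as long as some unassigned variable $x$ is heavy for $I$ and lies in no block already tested by $I$.

If the packing does not use $x$, add a block containing it. Then $I$ \emph{tests} the block containing $x$. With probability $1-\xi$ the test leaves the block unassigned. With probability $\xi$ it picks a uniformly random literal on the variables of the block, and gives the block a valid assignment that makes this literal true. The new piece is owned by $I$ and is called a \emph{guard} of $I$.

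\medskip
\noindent{\it Stage II (move).} Let $x$ be the variable resolved in deriving the current clause. If $x$ is unassigned, add a block containing it if necessary, and give its block any valid assignment. The new piece is owned by the window $\{u\}$ of level $0$. Move to the premise that is falsified.

\medskip
\noindent{\it Stage III (cleanup).} Retire every active window that contains no number larger than $u$ and to which fewer than $g$ held pieces belong. Next, erase every piece that is neither held nor a guard of an active window. Finally, remove every unassigned block from the packing, unless it was tested by a window that contains $u+1$.

\medskip
Thus the blocks tested by $I$ stay in the packing throughout $I$, and in particular they are pairwise disjoint. The guards of $I$ live for at least as long as $I$ is active. We first check that Lemma~\ref{lem:blocks} can always be applied.

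\begin{proposition}\label{prop:weights}
For every window $I$ of positive level, every chain has length at most $\ell$, and at most $3LbW^2$ variables are ever heavy for $I$.
\end{proposition}
\begin{proof}
Considering the last mark of a longest chain, we see that
$$2^{\lambda_j(T)}\le1+\sum_{(x,a,c):\ c<j,\ x\in V(T)}2\cdot2^{\lambda_a(T)} .$$
Sum this over all targets. A mark $(x,a,c)$ contributes less than $2\theta$, since $x$ is not heavy during $I_a$. There are at most $bW$ marks for each value of $c$. Hence, for all $j\le L+1$,
$$\sum_T2^{\lambda_j(T)}\le S+2\theta LbW=3S .$$
This bounds the length of a chain by $\log3S$. Each target has at most $W$ variables, so at most $3SW/\theta=3LbW^2$ variables are heavy.
\end{proof}

\begin{proposition}\label{prop:size}
At all times at most $2JR$ windows are active, and the packing has fewer than $M$ blocks.
\end{proposition}
\begin{proof}
A piece belongs to at most one window of each level. So after a cleanup, each level has at most $W/g=R$ active windows whose steps are all over. It has at most one other active window. This gives at most $J(R+1)\le2JR$ active windows.

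A variable triggers at most one test by a given window, so a window tests at most $3LbW^2$ blocks. Each block in the packing was held at the end of the previous step, or is the block of Stage II, or was tested by an active window. The number of blocks is therefore at most
$$W+1+2JR\cdot3LbW^2=R^6+1+6JbR^{13}L<R^{14}L\le M .$$
\end{proof}

\subsection{The walk avoids the targets}

A block or a piece \emph{meets} a target $T$ if it contains a variable of $T$.

\begin{proposition}\label{prop:good}
With positive probability, the following hold for every window $I$ of positive level and every target $T$.
\begin{enumerate}
\item At most $2R^2$ guards of $I$ meet $T$.
\item If $I$ tests at least $g$ blocks that meet $T$, then some guard of $I$ satisfies $T$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $I$ and $T$. The blocks tested by $I$ are disjoint, so at most $W$ of them meet $T$. Each test uses fresh randomness. The number of guards of $I$ that meet $T$ is therefore dominated by a binomial variable with mean $\xi W=R^2$, and item 1 fails with probability at most $e^{-R^2/3}$.

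Given the past, a test of a block that meets $T$ creates a guard satisfying $T$ with probability at least $\xi/(2b)$. So item 2 fails with probability at most $e^{-\xi g/(2b)}=e^{-R/(2b)}$.

Both bounds are at most $e^{-10\ell}$. At most $J\tau\le\ell S$ windows of positive level meet $\{1,\dots,\tau\}$, and there are at most $S$ targets. Since $2\ell S^2e^{-10\ell}<1$, the claim follows.
\end{proof}

Fix an outcome of the walk for which Proposition~\ref{prop:good} holds, and suppose that the walk stops at a target $T$. Let $\cX$ be the set of pieces that are held at the end of the last step. All of them meet $T$, and
\begin{equation}\label{eq:many}
|\cX|\ge W/b .
\end{equation}
Let $N(I)$ be the number of pieces of $\cX$ that belong to the window $I$.

Put $H=4JR^3$. By Proposition~\ref{prop:size} and item 1 of Proposition~\ref{prop:good}, at any time at most $H$ guards of active windows meet $T$. The cleanup rule then gives the following.

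\begin{quote}
$(*)$\quad At the end of any step, at most $H$ of the pieces of $\cX$ created so far are not held.
\end{quote}

\begin{proposition}\label{prop:recursion}
Every window $I$ of positive level satisfies
$$N(I)\le2g+\ell\max_jN(I_j).$$
\end{proposition}
\begin{proof}
We may assume that the walk entered $I$. Note that $4H\ell\le16\ell^2R^3\le g$.

Suppose first that $I$ was retired. At the end of the step in which this happened, all pieces belonging to $I$ had been created, and fewer than $g$ of them were held. By $(*)$, $N(I)\le g+H\le2g$.

Now suppose that $I$ is active when the walk stops. We sort the pieces of $\cX$ that belong to $I$ into five classes, placing each piece in the first class that applies. A piece that is not owned by $I$ belongs to a unique child, which we denote by $I_a$.

\medskip
\noindent{\it Class 1: guards of $I$.} There are at most $2R^2\le H$ of these.

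\medskip
\noindent{\it Class 2: pieces containing a variable $x$ that is heavy for $I$ during $I_a$.} Consider the step in which such a piece was created. It was created after the tests of $I$ in that step, and nothing is erased before Stage III. So $x$ was unassigned when those tests finished, and hence lay in a block tested by $I$. That block stays in the packing throughout $I$, so it is the block of the piece.

Different pieces of $\cX$ have disjoint blocks. If this class had $g$ members, then by Proposition~\ref{prop:good} a guard of $I$ would satisfy $T$. This guard is still alive when the walk stops, whereas $T$ is falsified at that time. So the class has fewer than $g$ members.

\medskip
\noindent{\it Class 3: pieces that are not held at the end of $I$.} By $(*)$ there are at most $H$ of these.

\medskip
For each remaining piece, let $c\ge a$ be the least index such that the piece is held at the end of $I_c$. Choose a variable $x$ of $T$ in the piece. Then $(x,a,c)$ is a mark of $I$.

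\medskip
\noindent{\it Class 4: pieces with $c>a$.} Consider their intervals $\{a,\dots,c\}$, and fix an index $j$. If such an interval contains $j$ and $c>j$, then the piece exists and is not held at the end of $I_j$. If $c=j$, the same is true at the end of $I_{j-1}$. By $(*)$, at most $2H$ intervals contain $j$. Interval graphs are perfect, so the intervals can be divided into $2H$ families of pairwise disjoint intervals. Each family gives a chain for $T$. By Proposition~\ref{prop:weights}, the class has at most $2H\ell$ members.

\medskip
\noindent{\it Class 5: pieces with $c=a$.} Taking one such piece for each value of $a$ that occurs gives a chain for $T$. So at most $\ell$ values occur, and the class has at most $\ell\max_jN(I_j)$ members.

\medskip
The first four classes have at most $g+2H+2H\ell\le2g$ members in total.
\end{proof}

A window of level $0$ owns at most one piece. By Proposition~\ref{prop:recursion} and induction, a window of level $i$ has $N(I)\le g(2\ell)^i$. Every piece belongs to the window of level $J$, so
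$$|\cX|\le g(2\ell)^J=\frac W{10b},$$
contradicting (\ref{eq:many}).

The walk therefore stops at a clause of $F$. That clause is falsified by valid assignments to blocks of an extendable packing, which contradicts item 3 of Lemma~\ref{lem:blocks}. This proves Theorem~\ref{thm:core}.

\medskip
It remains to deduce Theorem~\ref{thm:general}. Since $t\ge(\log n)^{200}$, the conclusion of Lemma~\ref{lem:expand} holds w.h.p., and we have $M\ge t^{0.98}$ and $10b\le M^{1/56}$. Theorem~\ref{thm:core} then gives
$$(2\ell)^J>M^{1/56}$$
for every refutation. As $S\ge\tau\ge M$, we have $J\le4\log\tau/\log M$ and $\log(2\ell)\le2\log\log S$. Taking logarithms yields
$$\log\tau\cdot\log\log S\ \ge\ \frac{\log^2M}{448}\ \ge\ \frac{\log^2t}{500}\,,$$
as required.

\section{Conclusions}\label{sec:concl}

Theorems~\ref{thm:general} and~\ref{thm:tree} show that general, regular and tree-like refutations of random $k$-CNF formulas all become polynomial at $m=n^{k-1-o(1)}$. For tree-like refutations the threshold is determined up to a constant factor. For the other two systems the $o(1)$ term is not determined, and we do not know whether reusing clauses lowers the threshold at all.

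For $n^{k/2}\le m\le n^{k-1-\epsilon}$, our bound on general refutations is only quasipolynomial. We expect the true size to be exponential in a power of $n$, but we have proved this only for refutations of polynomial depth. The loss comes from the factor $\ell$ in Proposition~\ref{prop:recursion}, which is paid once for every level of windows. A refutation of exponential depth would have too many levels.

The number of variables plays no role in the proof of Theorem~\ref{thm:core}. The walk uses only the properties in Lemma~\ref{lem:blocks}, and the fact that each literal of a block is true in some valid assignment. The same lower bound therefore holds for any CNF formula with such a system of blocks. It would be interesting to know whether the argument extends to polynomial calculus.

\end{document}
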